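# Pivoting Paths and Potentials in the Quantum Random Oracle Model

Claude

*Autonomous unpublished manuscript*

## Abstract

The classes PLS and PPAD, and hence CLS = PPAD ∩ PLS, are known to be unconditionally hard for classical algorithms relative to a random oracle. We ask what happens when the oracle can be queried in superposition.

First, we show that PPA is hard for quantum algorithms relative to a random oracle, as is PPA$_p$ for every prime $p$. The hard instances come from a finite-field counting argument that resembles complementary pivoting. Second, we show the same for PLS, and obtain a single quantum-hard problem in PLS ∩ PPP ∩ $\bigcap_p$ PPA$_p$. Third, we orient the pivoting path, and obtain a problem that reduces to EndOfPotentialLine, requires $2^{n^{\Omega(1)}}$ classical queries, and is solvable in quantum polynomial time. No computational assumption is used. We do not settle whether PPAD or CLS is hard for quantum algorithms in this model.

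## 1 Introduction

Total search problems in NP are classified by the argument that guarantees a solution. For PLS this is the existence of a local optimum [JPY88]. For PPAD it is the existence of a second end of a directed path, for PPA it is the undirected version of that fact, and for PPP it is the pigeonhole principle [Pap94]. The class PPA$_p$ replaces parity by counting modulo a prime $p$, so that PPA = PPA$_2$ [Pap94, GKSZ20].

The class CLS lies below all of these [DP11]. Fearnley, Gordon, Mehta, and Savani [FGMS17] studied it through EndOfPotentialLine, which combines a directed line with a potential. Their model was Lemke's algorithm for P-matrix linear complementarity problems. There, vertices are named by their tight constraints, a duplicate label determines the next pivot, and a potential records progress. It was later proved that CLS = PPAD ∩ PLS, and that EndOfPotentialLine is complete for this class [FGHS21, GHJ+22].

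Much of the evidence that these classes are hard rests on cryptographic or complexity assumptions [BPR15, HY17, CHK+19]. Relative to a random oracle, one can hope to use no assumption at all. Bitansky and Gerichter [BG20] achieved this for PLS. Very recently, Fleming et al. [FGG+26] achieved it for PPAD, and hence for CLS and PPA. They also showed that the subclass UEOPL has a solver making polynomially many queries.

Classical lower bounds of this kind need not extend to quantum algorithms. Yamakawa and Zhandry [YZ22] gave a search problem that, relative to a random oracle, is classically hard and quantumly easy. The quantum hardness of PPP follows from the collision lower bound [AS04], but we know of no unconditional quantum counterpart of the results for PPA or PLS.

**Our contribution.** We build a pivoting path and a potential, two ingredients that also appear in [FGMS17], out of a random oracle, and study them against quantum queries.

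Our main result is that PPA$_p$ is hard for quantum algorithms for every prime $p$ (Theorem 8). We work in a space of polynomials over a finite field, and let the oracle decide which constraints are tight. A pivot adds a polynomial that preserves the chosen tight constraints. To solve the problem, one must find a codeword whose hash values sum to zero. The hash function is essentially that of Haitner, Ishai, Omri, and Shaltiel [HIOS15], and the counting is in the style of the Chevalley–Warning arguments of [Pap94, GKSZ20]. Our observation is that one code can have enough dimension for the counting and still be list-recoverable enough for a quantum lower bound.

Our second result is that PLS is hard for quantum algorithms (Theorem 13). The instance follows [BG20], which builds on [DLM19], and we add the quantum analysis. Together, these results give one quantum-hard problem in PLS ∩ PPP ∩ $\bigcap_p$ PPA$_p$ (Theorem 14).

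Our third result is a superpolynomial quantum speed-up inside CLS (Theorem 19). We give a directed pivoting path whose ends solve a relaxation of the problem of [YZ22]. We claim no novelty for the classical hardness of CLS, which is due to [FGG+26], and our path may well be related to their construction. The additional point is that the hard problem can be chosen to be quantumly easy.

Our lower bounds stop short of PPAD, PPADS, and CLS. The path in our main result has no orientation that we can compute, and the oriented construction leads to a speed-up instead. Deciding whether these three classes are hard for quantum algorithms relative to a random oracle is the natural next problem.

## 2 Preliminaries

Let $\mathcal O:\{0,1\}^*\to\{0,1\}$ be uniformly random. A problem belongs to a relativized class if it reduces in polynomial time to the complete problem of that class, where the circuits may contain $\mathcal O$-gates. We use the following complete problems, for PPAD and CLS, for PLS, and for PPA$_p$, respectively.

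**Definition 1 (EndOfLine, EndOfPotentialLine).** In EndOfLine we are given circuits $S,P:\{0,1\}^n\to\{0,1\}^n$ with $P(0^n)=0^n\ne S(0^n)$. We must find $x$ with $P(S(x))\ne x$ or $S(P(x))\ne x\ne 0^n$.

In EndOfPotentialLine we are also given a non-negative integer potential $V$ with $V(0^n)=0$. An $x$ with $x\ne S(x)$, $P(S(x))=x$, and $V(S(x))\le V(x)$ is then also a solution.

**Definition 2 (LocalOpt).** Given circuits $N:\{0,1\}^n\to\{0,1\}^n$ and $V:\{0,1\}^n\to\mathbb N$, find $x$ with $V(N(x))\le V(x)$.

**Definition 3 (Lonely$_p$).** We are given a circuit $C:\mathbb Z_p^n\to\mathbb Z_p^n$. A string is *lonely* if it does not lie on a cycle of $C$ of length $p$. Given that $0^n$ is lonely, find another lonely string.

Our problems take input $1^\lambda$ and use several random functions, each read from its own part of $\mathcal O$. Algorithms are charged only for queries, and success probabilities include the choice of $\mathcal O$.

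We set $Q=2^{\lambda+2}$. For large $\lambda$, an algorithm that makes $2^\lambda+\mathrm{poly}(\lambda)$ queries to $\mathcal O$ can be simulated with $Q$ queries to any one of these functions. Indeed, each bit query costs two evaluations of the function, and the rest of $\mathcal O$ can be sampled internally.

Our quantum lower bounds use Zhandry's compressed oracle [Zha19], in a form due to Chiesa, Manohar, and Spooner [CMS19]. A *database* is a partial function $D:X\to\{0,1\}^r$, and a *property* $\mathcal P$ is a set of databases that does not contain the empty one. We call $\mathcal P$ *$\varepsilon$-stable* if the following holds for every $D$ with $|D|<Q$ and every $x\notin\mathrm{dom}\,D$. With probability at least $1-\varepsilon$ over a uniform $y$, the databases $D$ and $D\cup\{x\mapsto y\}$ are both in $\mathcal P$ or both outside it.

A database $W$ is a *witness* for $\mathcal P$ if every database of size at most $Q$ that contains $W$ is in $\mathcal P$.

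**Lemma 4.** *Let $\mathcal P$ be $\varepsilon$-stable, and let $H:X\to\{0,1\}^r$ be uniformly random. A quantum algorithm making $Q$ queries outputs a witness $W\subseteq H$ of size at most $s$ with probability at most*
$$\Big(3Q\sqrt\varepsilon+\sqrt{2s/2^r}\Big)^2 .$$

For completeness, a proof is given in Appendix A.

## 3 PPA$_p$ is Hard for Quantum Algorithms

In this section we define the problem Balance$_p$, reduce it to Lonely$_p$, and prove a quantum lower bound for it.

Fix a prime $p\le\lambda$, and set
$$k=\lambda^2,\qquad \sigma=\lambda+4,\qquad m=2\sigma,\qquad \kappa=(p-1)km,\qquad w=2\kappa .$$
Let $q$ be the least power of $p$ that exceeds $wm$, so that $q=O(\lambda^6)$. Let $\gamma$ generate $\mathbb F_q^*$. The *windows*
$$W_i=\{\gamma^{(i-1)m+e}:0\le e<m\},\qquad i\in[w],$$
are pairwise disjoint.

Let $\mathcal F$ be the set of polynomials over $\mathbb F_q$ of degree at most $\kappa$. For $f\in\mathcal F$, the *symbol* $c_i(f)\in\mathbb F_q^m$ lists the values of $f$ on $W_i$. This is a folded Reed–Solomon code.

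For each $i\in[w]$ and non-zero $a\in\mathbb F_q^m$, the oracle provides a uniform string $H(i,a)\in\{0,1\}^k$. We put $H(i,0)=0^k$. For $j\in[k]$, the set of windows that are *tight* in row $j$ is
$$B_j(f)=\{i\in[w]:\text{bit $j$ of }H(i,c_i(f))\text{ is }1\}.$$
We call $f$ *balanced* if $p$ divides $|B_j(f)|$ for every $j$. The zero polynomial is balanced.

**Definition 5 (Balance$_p$).** Find a non-zero balanced $f\in\mathcal F$.

### 3.1 Reduction from Balance$_p$ to Lonely$_p$

The set of *labels* of row $j$ at $f$ is
$$L_j(f)=\{*\}\cup\big([p-1]\times B_j(f)^{p-1}\big).$$
By Fermat's little theorem,
$$|L_j(f)|=1+(p-1)|B_j(f)|^{p-1}\equiv
\begin{cases}1 \pmod p&\text{if $p$ divides }|B_j(f)|,\\ 0\pmod p&\text{otherwise.}\end{cases}\tag{1}$$
A *vertex* is a pair $(f,\tau)$ with $f\in\mathcal F$ and $\tau\in L_1(f)\times\dots\times L_k(f)$. We group the vertices in two ways.

*Pivot groups.* Let $I(\tau)$ be the set of windows mentioned in $\tau$, so that $|I(\tau)|\le(p-1)k$. Let
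$$v_\tau(X)=\prod_{i\in I(\tau)}\prod_{x\in W_i}(X-x).$$
This is a non-zero element of $\mathcal F$, and adding it to $f$ preserves $c_i(f)$ for all $i\in I(\tau)$. So the pairs $(f+tv_\tau,\tau)$ with $t\in\mathbb F_p$ are $p$ distinct vertices. These groups partition the vertex set.

*Relabelling groups.* Sort each $L_j(f)$ and cut it into consecutive blocks of $p$ labels. By (1), one label is left over if $p$ divides $|B_j(f)|$, and none otherwise. Given $(f,\tau)$, take the least $j$ for which $\tau_j$ is not a leftover. The group of $(f,\tau)$ consists of the $p$ vertices obtained by letting $\tau_j$ range over its block.

All members of this group select the same $j$, so distinct groups are disjoint. A vertex is in no relabelling group exactly when all of its labels are leftovers. Hence there is one such vertex for each balanced $f$, and there are no others.

For $p=2$, alternating between the two groupings traces a path that starts at $(0,(*,\dots,*))$. As in Lemke's algorithm, each step either exchanges one label for another, or moves to a new point while keeping the labelled constraints tight.

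**Lemma 6.** *For every fixed prime $p$, Balance$_p$ reduces to Lonely$_p$ in polynomial time.*

*Proof.* Encode pairs $(f,\tau)$ injectively as strings $u\in\mathbb Z_p^{n}$ of polynomial length, with $(0,(*,\dots,*))$ encoded as $0^n$. We group the strings $(u,e)\in\mathbb Z_p^{n}\times\mathbb Z_p$ as follows.

- If $u$ does not encode a vertex, then $\{u\}\times\mathbb Z_p$ is a group.
- In the copy $e=0$, the vertices are grouped by relabelling.
- In each copy $e\ne0$, the vertices are grouped by pivoting.

Let $C$ cycle through each group in lexicographic order and fix every ungrouped string. Computing $C$ takes $w$ evaluations of $H$, polynomial arithmetic, and sorting lists of length $O(w^{p-1})$. So $C$ has a polynomial-size circuit.

The lonely strings correspond bijectively to the balanced polynomials, and $0^{n+1}$ corresponds to $f=0$. Every other lonely string therefore gives a solution of Balance$_p$. ∎

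### 3.2 The lower bound

We need a simple case of the list-recovery theorem of Guruswami and Rudra [GR08]. It is proved in Appendix B.

**Lemma 7.** *Let $T_1,\dots,T_w\subseteq\mathbb F_q^m$ each have size less than $2^{\sigma-1}$. Then at most $q^\sigma$ polynomials $f\in\mathcal F$ satisfy $c_i(f)\in T_i$ for all $i$.*

**Theorem 8.** *For all sufficiently large $\lambda$ and all primes $p\le\lambda$, a quantum algorithm making $2^\lambda$ queries solves Balance$_p$ with probability at most $2^{-2\lambda}$.*

*Proof.* We consider databases on the pairs $(i,a)$ with $a\neq0$. Let $D\in\mathcal P$ if there is a non-zero $f\in\mathcal F$ such that $D$ is defined on all non-zero symbols of $f$, and the recorded values sum to zero in $\mathbb F_p^k$. A non-zero $f$ has at most $\kappa/m<w$ zero symbols, so the empty database is not in $\mathcal P$.

Let $|D|<Q$ and $x\notin\mathrm{dom}\,D$. Adding an entry cannot take $D$ out of $\mathcal P$. Suppose that $D\notin\mathcal P$ and $D\cup\{x\mapsto y\}\in\mathcal P$, because of a polynomial $f$. Then $f$ uses the new entry, and each of its symbols lies in
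$$T_i=\{0\}\cup\{a:(i,a)\in\mathrm{dom}\,D\cup\{x\}\}.$$
These sets do not depend on $y$, and $|T_i|\le Q+1<2^{\sigma-1}$. By Lemma 7 there are at most $q^\sigma$ candidates for $f$. For each candidate, at most one $y\in\{0,1\}^k$ makes the sum vanish modulo $p$. So $\mathcal P$ is $\varepsilon$-stable with
$$\varepsilon=q^\sigma2^{-k}=2^{O(\lambda\log\lambda)-\lambda^2}\le2^{-\lambda^2/2}.$$

An algorithm that finds a solution can query its non-zero symbols and output the resulting entries. These form a witness of size at most $w$. By Lemma 4, this happens with probability at most $\big(3Q\,2^{-\lambda^2/4}+\sqrt{2w/2^k}\big)^2\le2^{-2\lambda}$. ∎

## 4 PLS is Hard for Quantum Algorithms

We now construct the potential. Let $h=\lambda+4$ and $r=\lambda^4$. The nodes of a complete binary tree of height $h$ are the strings $\pi$ of length at most $h$. A *tag* is a string in $\{0,1\}^r$, and $a[i]$ denotes bit $i$ of the tag $a$. The oracle provides a uniform tag $G(\pi)$ for each leaf $\pi$. It also provides a uniform tag $G(\pi,a_0,a_1)$ for each inner node $\pi$ and each pair of tags.

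For $i\in[r]$, we define an *$i$-opening* of $(\pi,a)$ recursively.

- If $\pi$ is a leaf, the opening is the empty sequence, and we require $G(\pi)=a$.
- Otherwise, it is a pair $(a_0,a_1)$ with $G(\pi,a_0,a_1)=a$, followed by an $i$-opening of $(\pi b,a_b)$, where $b=a[i]$.

A *certificate* for $\pi$ is a tag $a$ together with an $i$-opening of $(\pi,a)$ for every $i\in[r]$.

**Definition 9 (RootCertificate).** Find a certificate for the root.

**Lemma 10.** *RootCertificate reduces to LocalOpt in polynomial time.*

*Proof.* A leaf is certified with one query. Any certificates for $\pi0$ and $\pi1$, with tags $a_0$ and $a_1$, can be merged into a certificate for $\pi$. To do so, compute $a=G(\pi,a_0,a_1)$. For each $i$, prefix $(a_0,a_1)$ to the $i$-opening of the child $\pi a[i]$.

For $0\le t<2^h$, the first $t$ leaves split into complete subtrees, one for each non-zero bit of $t$. A *state* consists of such a counter $t$ and a certificate for the root of each of these subtrees. States have polynomial length and can be verified in polynomial time.

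Let $V$ be $t+1$ on a state with counter $t$, and $0$ on all other strings. Let $N$ send every non-state to the state with counter $0$. On a state with $t<2^h-1$, let $N$ certify the next leaf and merge certificates as in binary addition, which gives a state with counter $t+1$. Let $N$ fix the remaining states.

The only solutions are states with counter $2^h-1$. From such a state, certifying the last leaf and merging $h$ times gives a certificate for the root. ∎

For a database $D$ on the inputs of $G$, let $\mathrm{Op}_D(\pi,a)$ be the set of $i$ for which $(\pi,a)$ has an $i$-opening that uses only entries of $D$. Consider an entry $(\pi,a_0,a_1)\mapsto a$, and write $O_b=\mathrm{Op}_D(\pi b,a_b)$. We call this entry *lucky* if
$$\big|\{i:i\in O_{a[i]}\}\big|>\frac{|O_0|+|O_1|}{2}+\frac r{2h}.$$
Let $\mathcal P$ consist of the databases that have a lucky entry, or two entries with the same value.

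**Lemma 11.** *The property $\mathcal P$ is $\varepsilon$-stable for $\varepsilon=3Q2^{-r}+\exp(-r/(2h^2))$.*

*Proof.* Add an entry $x\mapsto y$, belonging to the node $\pi^*$, to a database $D$ with $|D|<Q$. Except with probability $3Q2^{-r}$, the tag $y$ occurs nowhere in $D$, either as a value or as an argument. Assume that this is so.

By induction on the height of $\pi$, the set $\mathrm{Op}(\pi,a)$ is unchanged for every $(\pi,a)\ne(\pi^*,y)$. Indeed, it is determined by old entries and by the sets attached to their arguments, and none of these arguments is $y$. So no old entry changes its status, and no new repeated value appears.

It remains to consider whether the new entry is lucky. Its sets $O_0$ and $O_1$ belong to the children of $\pi^*$, so they do not depend on $y$. The quantity $|\{i:i\in O_{y[i]}\}|$ is then a sum of $r$ independent indicators with total mean $(|O_0|+|O_1|)/2$. By Hoeffding's inequality, the entry is lucky with probability at most $\exp(-r/(2h^2))$. ∎

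**Lemma 12.** *The entries used by a certificate for the root form a witness for $\mathcal P$.*

*Proof.* Let $|D|\le Q$ and $D\notin\mathcal P$. Let $\ell(\pi)$ be the number of leaves in the subtree of $\pi$ that have an entry in $D$. We claim that, for every node $\pi$ of height $e$ and every tag $a$,
$$|\mathrm{Op}_D(\pi,a)|\le \frac{r\,\ell(\pi)}{2^e}+\frac{er}{2h}.$$
This is clear for leaves. At an inner node, at most one entry has value $a$, and this entry is not lucky. So the claim follows by averaging the bounds for the two children and adding $r/(2h)$.

At the root, the bound is at most $r(Q/2^h+1/2)=3r/4$. So $D$ does not contain a certificate for the root. ∎

**Theorem 13.** *For all sufficiently large $\lambda$, a quantum algorithm making $2^\lambda$ queries solves RootCertificate with probability at most $2^{-2\lambda}$.*

*Proof.* A certificate uses at most $r(h+1)$ entries, and Lemma 11 gives $\varepsilon\le2^{-\lambda^2/2}$ for large $\lambda$. Now apply Lemmas 4 and 12. ∎

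Finally, we combine our problems into one.

**Theorem 14.** *There is a problem $\Pi$ in PLS ∩ PPP ∩ $\bigcap_p$ PPA$_p$, relative to every oracle, with the following property. For large $\lambda$, a quantum algorithm making $2^\lambda$ queries to a random oracle solves $\Pi$ on input $1^\lambda$ with probability at most $2^{-\lambda}$. In particular, with probability $1$ over $\mathcal O$, the class (PPA ∩ PLS)$^{\mathcal O}$ is not contained in FBQP$^{\mathcal O}$.*

*Proof.* Let a solution of $\Pi$ be any one of the following:

- a solution of Balance$_p$ for some prime $p\le\lambda$;
- a solution of RootCertificate;
- a collision of a random function $\{0,1\}^{r+1}\to\{0,1\}^r$.

All of these can be verified in polynomial time. Membership in PPP comes from the collision, and membership in PLS from Lemma 10. Membership in PPA$_p$ follows from Lemma 6, with the finitely many inputs $\lambda<p$ solved by brute force.

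Containing a collision is a $Q2^{-r}$-stable property, so Lemma 4 bounds the probability of finding one by $2^{-2\lambda}$. With Theorems 8 and 13, the total success probability is at most $(\lambda+2)2^{-2\lambda}\le2^{-\lambda}$.

Now fix a polynomial-time quantum algorithm. By Markov's inequality, for large $\lambda$ the oracles on which it solves input $1^\lambda$ with probability at least $2/3$ have measure $O(2^{-\lambda})$. Since there are countably many algorithms, the last claim follows. ∎

## 5 A Quantum Speed-up in CLS

In this section we orient the pivoting path. We first recall the result that we use for the quantum algorithm.

### 5.1 The algorithm of Yamakawa and Zhandry

We now choose new parameters. Let $q=4^b$, $m=2^b+1$, and $n=2^b-1$, so that $nm=q-1$. Define windows $W_1,\dots,W_n$ and symbols $c_i(f)\in\mathbb F_q^m$ as in Section 3. The oracle provides independent uniform functions $H_1,\dots,H_n:\mathbb F_q^m\to\{0,1\}$.

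**Theorem 15 ([YZ22], where (a) is based on [GR08]).** *There are constants $\rho\in(5/6,1)$, $\zeta>0$, and $0<c<c'<1$ such that the set $\mathcal C$ of polynomials over $\mathbb F_q$ of degree at most $\rho(q-1)$ has the following properties.*

*(a) For any sets $T_1,\dots,T_n$ of size at most $2^{n^c}$, at most $2^{O(n^{c'})}$ elements $f\in\mathcal C$ have $c_i(f)\in T_i$ for at least $(1-\zeta)n$ values of $i$.*

*(b) A polynomial-time quantum algorithm outputs, with probability $1-n^{-\omega(1)}$, an $f\in\mathcal C$ with $H_i(c_i(f))=1$ for all $i$.*

Decreasing $\zeta$ preserves (a), so we assume that $\zeta<1-\rho$.

### 5.2 Polynomial-time reduction to EndOfPotentialLine

Let $k=(n-1)/2$. For $j\in[k]$, write $y_j=c_{2j-1}(f)$ and $s_j=c_{2j}(f)$. These play the roles of the complementary variables in a linear complementarity problem.

- We call $y_j$ *tight* if $y_j=0$ or $H_{2j-1}(y_j)=1$.
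- We call $s_j$ *tight* if $s_j\ne0$ and $H_{2j}(s_j)=0$.

We call $f$ *complementary* if exactly one of $y_j$ and $s_j$ is tight for every $j$. The zero polynomial is complementary.

**Definition 16 (Complementarity).** Find a non-zero complementary $f\in\mathcal C$.

**Lemma 17.** *Complementarity reduces to EndOfLine in polynomial time.*

*Proof.* Let $\mathcal C_0$ be the set of polynomials of degree at most $km$ whose coefficient of $X^{km}$ is $0$ or $1$. Since $km<(q-1)/2$, we have $\mathcal C_0\subseteq\mathcal C$.

A *vertex* is a pair $(f,A)$ with $f\in\mathcal C_0$ and $A\subseteq[k]$, such that $s_j$ is tight for $j\in A$ and $y_j$ is tight for $j\notin A$. Its *parity* is that of $|A|$ plus the coefficient of $X^{km}$ in $f$. A *duplicate label* is an index $j$ for which both $y_j$ and $s_j$ are tight. There are two kinds of edges.

- Let $v_A$ be the monic polynomial of degree $km$ that vanishes on $W_{2j}$ for $j\in A$, and on $W_{2j-1}$ for $j\notin A$. A *pivot edge* joins $(f,A)$ to $(f+v_A,A)$. The latter is a vertex, because the symbols selected by $A$ are unchanged.
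- If $f$ has a duplicate label, let $j$ be the least one. A *relabelling edge* joins $(f,A)$ to $(f,A\triangle\{j\})$.

Both operations are involutions, the first because the characteristic is $2$, and both change the parity. We direct pivot edges from even to odd, and relabelling edges from odd to even. Each vertex then has at most one predecessor and at most one successor, and both can be computed in polynomial time.

Every vertex has a pivot edge. A vertex lacks a relabelling edge exactly when its polynomial is complementary. The only vertex with $f=0$ is $(0,\emptyset)$, which is even and is therefore the start of a line. We encode it as the all-zero string.

Let $S$ and $P$ return the successor and the predecessor, or their input if there is none. Strings that are not vertices become self loops. Every solution of this instance is a vertex whose polynomial is non-zero and complementary. ∎

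The next lemma adapts the classical lower bound of [YZ22].

**Lemma 18.** *A classical algorithm making $2^{n^c-1}$ queries solves Complementarity with probability $2^{-\Omega(n)}$.*

*Proof.* We may assume that the algorithm is deterministic and, at the cost of $n$ more queries, that it queries every symbol of its output. Call a symbol of $f$ *known* if it is zero or has been queried. Let $t=\lceil(1-\zeta)n\rceil$.

A non-zero $f\in\mathcal C$ starts with at most $\rho n<t$ known symbols, and each query adds at most one. So at some point the output has exactly $t$ known symbols. By Theorem 15(a), at most $L=2^{O(n^{c'})}$ polynomials ever reach this number. List the non-zero ones in the order in which they do so, breaking ties in a fixed way.

Condition on the history up to the moment at which the $i$-th polynomial joins the list. At least $(n-t-1)/2$ of its pairs $(y_j,s_j)$ then contain a symbol that is not known. Each such pair has exactly one tight member with probability $1/2$, independently of the others. A union bound over $i\le L$ gives a success probability of at most $L\cdot2^{-(n-t-1)/2}=2^{-\Omega(n)}$. ∎

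It remains to supply the potential. Göös et al. [GHJ+22] proved that every problem that reduces to both EndOfLine and LocalOpt also reduces to EndOfPotentialLine. Their proof is black-box, so it holds relative to every oracle.

**Theorem 19.** *There is a problem $\Pi'$ that reduces to EndOfPotentialLine relative to every oracle, and that satisfies the following relative to a random oracle.*

1. *A polynomial-time quantum algorithm solves it with probability $1-n^{-\omega(1)}$.*
2. *Every classical algorithm making $2^{n^c-1}$ queries solves it with probability $2^{-\Omega(n)}$.*

*In particular, with probability $1$ over $\mathcal O$, the class CLS$^{\mathcal O}$ contains a problem that is in FBQP$^{\mathcal O}$ but not in FBPP$^{\mathcal O}$.*

*Proof.* On input $1^n$ with $n=2^b-1$, let a solution of $\Pi'$ be a solution of either Complementarity or RootCertificate with $\lambda=n$. Other input lengths are given a trivial solution. By Lemmas 10 and 17 and [GHJ+22], $\Pi'$ reduces to EndOfPotentialLine. Item 2 follows from Lemma 18 and Theorem 13.

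For item 1, run the algorithm of Theorem 15(b). If its output $f$ has $H_i(c_i(f))=1$ for all $i$, then every $y_j$ is tight and no $s_j$ is tight, so $f$ is complementary. The zero polynomial satisfies this condition with probability only $2^{-n}$.

By Markov's inequality and the Borel–Cantelli lemma, for almost every oracle this algorithm succeeds with probability at least $2/3$ on all but finitely many inputs. Solutions for the exceptions can be hard-wired. The classical claim follows from item 2 as in the proof of Theorem 14. ∎

## A Proof of Lemma 4

Give each $x\in X$ a register with basis $\{0,1\}^r\cup\{\bot\}$, so that joint basis states are databases. Let $|u\rangle$ be the uniform superposition over $\{0,1\}^r$, and define
$$U|x,z\rangle|D\rangle=|x,z\oplus D(x)\rangle|D\rangle,$$
where $z\oplus\bot=z$. Querying a random $H$ is equivalent to applying $U$ with every register initialized to $|u\rangle$.

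Let $|\phi\rangle=(|\bot\rangle-|u\rangle)/\sqrt2$. The reflection $R_x=I-2|\phi\rangle\langle\phi|$ on register $x$ exchanges $|\bot\rangle$ and $|u\rangle$. We conjugate the whole computation by $R=\bigotimes_xR_x$. The initial database is now empty, and a query at $x$ acts as $R_xUR_x$. This changes only register $x$, so the state $\psi_t$ after $t$ queries is supported on databases of size at most $t$.

Let $P$ project onto the databases in $\mathcal P$. It commutes with the algorithm's own operations, and $P\psi_0=0$.

Fix the query point $x$ and the restriction $D$ of the database to $X\setminus\{x\}$, where $|D|<Q$. Both $P$ and the query preserve the corresponding subspace. On it, $P$ equals $E$ or $I-E$, where $E$ projects register $x$ onto those $y$ whose addition changes membership in $\mathcal P$. By stability, $\|E\phi\|\le\sqrt{\varepsilon/2}$, and so
$$\|[R_x,E]\|\le2\|E\phi\|\le\sqrt{2\varepsilon}.$$
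Since $U$ commutes with $E$, we get $\|[R_xUR_x,E]\|\le2\sqrt{2\varepsilon}\le3\sqrt\varepsilon$. These subspaces are mutually orthogonal, so each query increases $\|P\psi_t\|$ by at most $3\sqrt\varepsilon$. The final state $\psi$ therefore satisfies $\|P\psi\|\le3Q\sqrt\varepsilon$.

Let $\Lambda_W$ project onto the databases that contain $W$. The success probability is
$$\Big\|\sum_W|W\rangle\langle W|\otimes R\Lambda_WR\,\psi\Big\|^2,$$
where the sum is over witnesses of size at most $s$ in the output register.

On the registers in $\mathrm{dom}\,W$, both $\Lambda_W$ and $R\Lambda_WR$ are rank-one projections, and elsewhere both are the identity. Since $\langle y|R_x|y\rangle=1-2^{-r}$,
$$\|R\Lambda_WR-\Lambda_W\|\le\sqrt{1-(1-2^{-r})^{2s}}\le\sqrt{2s/2^r}.$$
As each $W$ is a witness, $\Lambda_W\psi=\Lambda_WP\psi$. The square root of the success probability is therefore at most $\|P\psi\|+\sqrt{2s/2^r}$. ∎

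## B Proof of Lemma 7

We look for a non-zero polynomial $\Psi(X,Y_0,\dots,Y_{\sigma-1})$ over $\mathbb F_q$ that has degree less than $\sigma\kappa$ in $X$ and degree at most $1$ in each $Y_e$. We require that
$$\Psi\big(\gamma^{(i-1)m+e},a_e,a_{e+1},\dots,a_{e+\sigma-1}\big)=0$$
for all $i\in[w]$, all $(a_0,\dots,a_{m-1})\in T_i$, and all $0\le e<\sigma$. There are fewer than $w\sigma2^{\sigma-1}=\sigma\kappa2^\sigma$ homogeneous linear conditions on $\sigma\kappa2^\sigma$ coefficients, so $\Psi$ exists.

Suppose that $c_i(f)\in T_i$ for all $i$. The polynomial
$$\Psi\big(X,f(X),f(\gamma X),\dots,f(\gamma^{\sigma-1}X)\big)$$
has degree less than $2\sigma\kappa$ and has $w\sigma=2\sigma\kappa$ distinct roots. So it is identically zero.

Let $\xi$ be a root of $X^{q-1}-\gamma$ in an extension field. Then $\xi^{q^e}=\gamma^e\xi$ for all $e$. Since $\gamma$ has order $q-1$, the element $\xi$ has degree $q-1$ over $\mathbb F_q$. Moreover $f(\gamma^e\xi)=f(\xi)^{q^e}$, so $f(\xi)$ is a root of
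$$\Theta(Y)=\Psi\big(\xi,Y,Y^q,\dots,Y^{q^{\sigma-1}}\big).$$

As $\sigma\kappa<q-1$, substituting $\xi$ for $X$ leaves $\Psi$ non-zero. Distinct multilinear monomials in the $Y_e$ become distinct powers of $Y$. Hence $\Theta$ is a non-zero polynomial of degree less than $q^\sigma$. Finally, $\kappa<q-1$, so $f(\xi)$ determines $f$. There are therefore at most $q^\sigma$ choices for $f$. ∎
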